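# Kolyvagin's theorem for plectic Heegner points of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plectic Heegner points and mock plectic invariants are $p$-adic integrals attached to CM points. They are conjectured to be regulators of $r$ independent global points on an elliptic curve. We prove, for every $r$, that they vanish when the Selmer rank exceeds $r$, and that they are regulators of global Selmer classes when it equals $r$. In smaller rank they are multiples of a Pfaffian of global classes. This proves the Kolyvagin-type implication conjectured by Fornea and Gehrmann for all CM extensions, and their algebraicity conjecture for these extensions up to a $p$-adic scalar. There is no hypothesis on $p$ or on the mod $p$ Galois representation.

## 1. Introduction

### 1.1. Setting

Let $F$ be a totally real field, $K/F$ a CM quadratic extension, $A/F$ a modular elliptic curve, and $p$ a prime. Fix the following data.

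* A quaternion algebra $B\supset K$ over $F$ which is either totally definite or split at exactly one real place ("indefinite"). We require $A$ to have multiplicative reduction at the finite primes ramified in $B$.
* A nonempty set $S$ of primes above $p$ which are inert in $K$, split in $B$, and of multiplicative reduction for $A$.
* A character $\chi:\mathrm{Gal}(H/K)\to\overline{\mathbb Q}_p^\times$, where $H$ is a ring class field of conductor prime to $S$.

Put $r=|S|$ in the definite case and $r=|S|+1$ in the indefinite case. Let $L=\mathbb Q_p(\chi)$, with ring of integers $O$, and put $M=T_pA\otimes O$ and $V=M\otimes_O L$. The primes of $S$ split completely in $H/K$, and we fix $K$-embeddings $H\to K_{\mathfrak p}$. Set
$$\mathrm{Sel}=H^1_f(H,V)^\chi,\qquad s=\dim_L\mathrm{Sel},\qquad N_{\mathfrak p}=H^1_f(K_{\mathfrak p},V).$$

In the definite case there is the *plectic Heegner point* $P^\chi\in\bigotimes_S N_{\mathfrak p}$ of Fornea and Gehrmann [FG1]. In the indefinite case there is a *plectic Heegner class* $\kappa^\chi\in\bigotimes_S N_{\mathfrak p}\otimes H^1(H,V)^\chi$. When $F=\mathbb Q$, one component of $\kappa^\chi$ is the mock plectic invariant of Darmon and Fornea [DF]. Both objects are defined in §2, and we write $\Pi$ for either one.

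For $x_1,\dots,x_r\in \mathrm{Sel}$ put
$$\det(x_1\wedge\dots\wedge x_r)=\sum_{\pi\in\mathfrak S_r}\mathrm{sign}(\pi)\,\mathrm{loc}_{\mathfrak p_1}x_{\pi(1)}\otimes\dots\otimes\mathrm{loc}_{\mathfrak p_r}x_{\pi(r)},$$
where in the indefinite case the last factor is not localized. Following the plectic philosophy of Nekovář and Scholl [NS], the papers [FG1], [DF] and [Fo] conjecture that $\Pi$ is such a determinant of global points, and that it controls curves of rank $r$ as a Heegner point controls curves of rank one.

### 1.2. Results

**Theorem A.**

1. If $s>r$, or if $s\not\equiv r \pmod 2$, then $\Pi=0$.
2. If $s=r$, then $\Pi=\det(w)$ for some $w\in\bigwedge^r\mathrm{Sel}$.
3. For every $s$, the element $\Pi$ is an $L$-multiple of the Pfaffian regulator of global cohomology classes defined in §7.

Part 3 gives an arithmetic meaning to plectic points in rank less than $r$, for which [FG1] had no prediction.

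**Corollary B.** Suppose that $\dim_L(A(H)\otimes L)^\chi\ge r$. Then
$$\Pi=\det(w)\quad\text{for some } w\in\textstyle\bigwedge^r(A(H)\otimes L)^\chi .$$
If moreover $\Pi\neq0$, then $\dim_L(A(H)\otimes L)^\chi=r$ and $(T_p\text{Ш}(A/H)\otimes L)^\chi=0$. For $\chi=1$ this says that $A(K)$ has rank $r$ and $\text{Ш}(A/K)[p^\infty]$ is finite.

For CM extensions, the second assertion proves the main implication of [FG1, Conjecture 1.5]. The first is [FG1, Conjecture 1.3] with $p$-adic coefficients.

**Corollary C.** Let $E/\mathbb Q$ and $K$ be as in [DF], let $\mathcal Q$ be the mock plectic invariant, and suppose that $L(E/K,1)=0$. Then $\mathcal Q$ lies in the $K_p$-span of the image of
$$\textstyle\bigwedge^2H^1_f(K,V_pE)\to H^1_f(K,V_pE)\otimes K_p,\qquad x\wedge x'\mapsto x\otimes\log_E^{a_p}x'-x'\otimes\log_E^{a_p}x,$$
where $\log_E^{a_p}=\log_E\circ(1-a_p\sigma_p)$ and $\sigma_p$ generates $\mathrm{Gal}(K_p/\mathbb Q_p)$. If $E(K)$ has rank at least two, or if $\text{Ш}(E/K)[p^\infty]$ is finite, the source may be replaced by $\bigwedge^2E(K)$.

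In these last two cases, this is the regulator conjecture of [DF, §3.8] up to a scalar.

**What is not proved.** We do not show that the scalar in Theorem A is algebraic, nor that it is nonzero. So the rationality of $w$ remains open, as does the conjectured converse, which predicts when $\Pi\ne 0$.

### 1.3. Earlier results

For $r=1$ the point $P^\chi$ is a Heegner point, and Theorem A is Kolyvagin's theorem [Ko] in the general form due to Nekovář [Ne1]. For $r\ge2$, the results known to me concern the "minus part" of $\Pi$, which is the component computed by anticyclotomic derivatives.

* [FG2] treats polyquadratic base change, where the rank is accounted for by classical Heegner points. It proves algebraicity, and gives a nonvanishing criterion, for a projection of the minus part.
* [FG3] treats $F=\mathbb Q$, $r=2$ and $p\geq5$, with surjective mod $p$ representation and a ramification condition. It proves that $L(E/K,1)=0$ and $\mathcal Q\neq0$ imply $s=2$.

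Hernández and Molina [HM] express plectic points as derivatives of $p$-adic $L$-functions in families. Fornea [Fo] introduced plectic Heegner classes, for $p\ge5$ and large residual image, and states their arithmetic properties as conjectures. We construct $\kappa^\chi$ afresh and characterize it by a uniqueness property. We use nothing from [Fo] and do not carry out a formal comparison with it.

### 1.4. Method

View $\Pi$ as a multilinear function of $\psi=(\psi_{\mathfrak p})\in\prod_S N_{\mathfrak p}^*$. When every $\psi_{\mathfrak p}$ is nonzero, we define a Selmer group $\mathrm{Sel}_\psi$ by replacing $N_{\mathfrak p}$ with the other Lagrangian subspace containing $\ker\psi_{\mathfrak p}$ (§4). The main step is the following.

**Theorem D.** If $\kappa^\chi(\psi)\ne0$, then $\mathrm{Sel}_\psi=L\,\kappa^\chi(\psi)$. If $P^\chi(\psi)\neq0$, then $\mathrm{Sel}_\psi=0$.

The group $\mathrm{Sel}_\psi$ is the kernel of an alternating matrix whose Pfaffian is multilinear in $\psi$. Theorem D, applied to all $\psi$, then says that one multilinear form vanishes wherever another does. This forces the two forms to be proportional.

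The use of Hida families in this setting was suggested in [DF] and goes back to [GS], [BD2] and [GR]. The universal norm argument in §4 follows Howard [Ho]. The descent in §5 is Kolyvagin's, with bounded denominators as in [Ne1].

We use the following standard facts.

**(F1)** Since $A$ has a multiplicative prime, it has no CM. By Serre's theorem the representation $\rho$ on $T_pA$ has open image. Hence, if $M'$ is a lattice in a successive extension of copies of $V$, the groups $H^0(K^{ab},M'/p^m)$ are killed by a power of $p$ independent of $m$.

**(F2)** (Liu [Li].) Let $M'$ be a $\mathbb Z_p$-lattice in a representation of the Galois group of a $p$-adic field. Suppose every $M'/p^m$ is a subquotient of a lattice in a semistable (resp. crystalline) representation with Hodge–Tate weights in $\{0,1\}$. Then $M'[1/p]$ is semistable (resp. crystalline).

**(F3)** ([BK, 3.11].) For an abelian variety over a $p$-adic field, $H^1_e=H^1_f=H^1_g$ is the Kummer image. In residue characteristic different from $p$, the rational $H^1$ is zero. In both cases an integral class is a Kummer class if and only if its rational image lies in $H^1_f$.

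## 2. Definitions

In the indefinite case we also allow $S=\emptyset$ in §§2–5, provided $A$ has a multiplicative prime.

### 2.1. Notation

Put $G=B^\times/F^\times$ and $C=K^\times/F^\times$, viewed as algebraic groups over $F$. A subscript $S$ denotes a product over $S$. We write $\Gamma_k$ for the absolute Galois group of $k$, and $|\ell|$ for the norm of a prime $\ell$. The Artin map $\mathrm{art}$ sends uniformizers to geometric Frobenius elements.

For $\mathfrak p\in S$, choose an $\mathcal O_{\mathfrak p}$-basis of $\mathcal O_{K_{\mathfrak p}}$ and identify $B_{\mathfrak p}=\mathrm{End}_{F_{\mathfrak p}}(K_{\mathfrak p})=M_2(F_{\mathfrak p})$, compatibly with $K$. Put $\mathcal H_{\mathfrak p}=K_{\mathfrak p}\smallsetminus F_{\mathfrak p}$, and $f_\tau(v_1,v_2)=v_1-\tau v_2$ for $\tau\in\mathcal H_{\mathfrak p}$. Let $\tau^\circ_{\mathfrak p}$ be the fixed point of $C_{\mathfrak p}$ at which $t$ acts on the tangent line by $t/\bar t$. Equivalently,
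$$f_{\tau_{\mathfrak p}^\circ}(tv)=t\,f_{\tau_{\mathfrak p}^\circ}(v)\qquad(t\in K_{\mathfrak p}^\times).\tag{2.1}$$

Let $q_{\mathfrak p}$ be the Tate period of $A$, and put $\mathrm{sgn}(g)=\prod_S a_{\mathfrak p}^{\operatorname{ord}\det g_{\mathfrak p}}$ for $g\in G_S$. Tate's uniformization identifies $N_{\mathfrak p}^*$ with the space of continuous homomorphisms $\psi_{\mathfrak p}:K_{\mathfrak p}^\times\to L$ that kill $q_{\mathfrak p}$. Write $\bar\psi_{\mathfrak p}(t)=\psi_{\mathfrak p}(\bar t)$.

Let $U^S\subset G(\mathbb A_f^S)$ be the Eichler level of the newform of $A$ on $G$. Let $\mathrm{Iw}\subset G_S$ be the stabilizer of $\mathcal O_S\subset\mathbb P^1(F_S)$.

### 2.2. A Banach representation of $G_S$

In the definite case, let $\mathcal A$ be the space of continuous functions $G(F)\backslash G(\mathbb A_f)/U^S\to L$ on which $T_\ell=a_\ell$ for all good $\ell\nmid p$. Let $\varphi\in\mathcal A$ be the newform.

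In the indefinite case, let $Y_U\subset X_U$ be the Shimura curve of level $U=U^SU_S$ and its compactification, with Jacobian $J_U$. Put $X=\varprojlim X_U$ and $\mathbf J=\varprojlim T_pJ_U$, where the limits are over $U_S$. The group $G_S$ acts on both on the right. Define
$$\mathcal A(V')=\mathrm{Hom}^{\rm cts}_{\Gamma_F}(\mathbf J,V'),\qquad (g\beta)(y)=\beta(yg),\qquad \mathcal A=\mathcal A(V).$$
By the Eichler–Shimura relation, $T_\ell=a_\ell$ on $\mathcal A$. Let $\varphi\in\mathcal A$ be induced by a modular parametrization of level $U^S\mathrm{Iw}$.

We twice use that the tower $(Y_U)$ is étale, in Lemma 2.1 and in (H1) below. There we tacitly replace $U^S$ by a small normal subgroup, and take invariants under the finite quotient after inverting $p$.

The tower has finitely many geometric components. Fix a good prime $\ell_0\nmid p$ acting trivially on them, and put $\eta=T_{\ell_0}-|\ell_0|-1$. This operator kills the geometric $H^0$ and acts on $\mathcal A$ as a nonzero integer.

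**Lemma 2.1.** Let $\mathfrak p\in S$. No nonzero vector of $\mathcal A$ is fixed by $\mathrm{SL}_2(F_{\mathfrak p})$ in the definite case, or by $\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$ in the indefinite case. Also $\varphi\neq0$.

*Proof.* In the definite case, such a function factors through the reduced norm, by strong approximation and continuity. So $T_\ell^2=(|\ell|+1)^2$ on it, and it is zero by Hasse's bound.

In the indefinite case, the Hochschild–Serre sequence shows that $\eta$ kills the kernel and cokernel of
$$H^1(Y_{U,\bar F},M/p^m)\to\big(\varinjlim_{U'} H^1(Y_{U',\bar F},M/p^m)\big)^{U_S}.$$
The statement about the kernel gives $\varphi\ne0$.

Suppose that $\beta:\mathbf J\to M$ is nonzero and fixed by $\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$. For each $m$, the class $\eta^2\beta \bmod p^m$ has a canonical preimage at some level $U$ with $U_{\mathfrak p}=\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$, namely $\eta$ times any preimage of $\eta\beta$. Being canonical, it is Galois-equivariant.

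The image of $\beta$ spans $V$. So, for some $b$ independent of $m$, the module $M/p^{m-b}$ is a subquotient of $H_1(Y_{U,\bar F},O)$. The latter is crystalline at $\mathfrak p$, because the level is prime to $\mathfrak p$. By (F2), $V$ is crystalline at $\mathfrak p$. This contradicts multiplicative reduction. ∎

In both cases $\varphi$ generates the Steinberg representation twisted by $\mathrm{sgn}$. Hence
$$\mu(g\,\mathcal O_S)=\mathrm{sgn}(g)\,g\varphi$$
defines a bounded $\mathcal A$-valued measure on $\mathbb P^1(F_S)$.

### 2.3. Primitives

A *$\psi$-primitive* is a map $\mathcal H_S\to\mathcal A$, $\tau\mapsto\Phi_\tau$, whose linear extension to divisors satisfies
$$g\Phi_\tau=\mathrm{sgn}(g)\,\Phi_{g\tau}\qquad(g\in G_S),\tag{P1}$$
$$\Phi\Big(\bigotimes_{S}([\tau_{\mathfrak p}]-[\tau'_{\mathfrak p}])\Big)=\int_{\mathbb P^1(F_S)}\prod_{S}\psi_{\mathfrak p}\Big(\frac{\xi_{\mathfrak p}-\tau_{\mathfrak p}}{\xi_{\mathfrak p}-\tau'_{\mathfrak p}}\Big)d\mu(\xi).\tag{P2}$$
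Existence is proved in §3 and §6.

**Lemma 2.2.** A $\psi$-primitive is unique. Consequently it is multilinear in $\psi$.

*Proof.* For $I\subset S$, let $\mathcal D_I$ be the tensor product of the groups $\mathrm{Div}^0\mathcal H_{\mathfrak p}$ for $\mathfrak p\in I$ and $\mathrm{Div}\,\mathcal H_{\mathfrak p}$ for $\mathfrak p\notin I$. The difference $\Phi$ of two primitives kills $\mathcal D_S$.

Suppose it kills $\mathcal D_{I\cup\{\mathfrak p\}}$. For $D\in\mathcal D_I$ and $g\in G_{\mathfrak p}$ we have $gD-D\in\mathcal D_{I\cup\{\mathfrak p\}}$, so $g\Phi(D)=\mathrm{sgn}(g)\Phi(D)$. By Lemma 2.1, $\Phi(D)=0$. Descending induction on $I$ gives $\Phi=0$. ∎

### 2.4. The invariants

Fix any $g_0\in G(\mathbb A_f^S)$. Choose a compact open subgroup $Z=\prod Z_v$ of $C(\mathbb A_f^S)\cap g_0U^Sg_0^{-1}$ with $C(F)\cap ZC_S=1$. Shrinking $Z$ and enlarging $H$, we may assume that $H$ is the class field of $ZC_S$. Let $H_\infty$ be the class field of $Z$, so that $\mathrm{Gal}(H_\infty/H)=C_S$.

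In the definite case, define
$$P^\chi(\psi)=\sum_{t\in C(F)\backslash C(\mathbb A_f)/ZC_S}\chi(\mathrm{art}\,t)^{-1}\,\Phi_{\tau^\circ}(tg_0).$$
Fornea and Gehrmann extend $\mu$, equivariantly and within the Hecke eigenspace of $A$, to a space containing the functions $\bigotimes(\xi_{\mathfrak p}-\tau_{\mathfrak p})$. They then take the toric period of the value at $\tau^\circ$ [FG1, §1.3]. Composed with $\bigotimes\psi_{\mathfrak p}$, these values form a $\psi$-primitive. By Lemma 2.2, $P^\chi$ is their point, up to a nonzero constant and the convention for the Artin map, which exchanges $\chi$ and $\chi^{-1}$.

In the indefinite case, fix $\bar F\subset\mathbb C$ above the split real place. Let $z\in\mathbb C\smallsetminus\mathbb R$ be the fixed point of $C(F)$ with tangent character $t/\bar t$. Shimura's reciprocity law reads $\mathrm{art}(t)[z,g]=[z,tg]$. Thus $Q=[z,g_0]$ lies in $X(H_\infty)$, and $\mathrm{art}(t)Q=Qt$ for $t\in C_S$.

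Let $Q'\in X(k)$, and let $\beta\in\mathcal A(M')$ for a lattice $M'$. Modulo each $p^m$, the map $\beta$ factors through some $T_pJ_U$. Pushing forward the Kummer classes of the divisors $\eta Q'$ therefore defines a class $\beta(Q')\in H^1(k,M')$. It satisfies $(g\beta)(Q')=\beta(Q'g)$.

Suppose that $M'$ is as in (F1) and that $C_S$ acts on $\beta$ through a character $\omega$. Since $H^0(H_\infty,M')=0$, inflation–restriction shows that $\beta(Q)$ descends uniquely to
$$\beta(Q)\in H^1(H,M'\otimes\omega^{-1}).\tag{2.2}$$
By (P1), $C_S$ fixes $\Phi_{\tau^\circ}$. Define
$$y=\Phi_{\tau^\circ}(Q)\in H^1(H,V),\qquad \kappa^\chi(\psi)=\sum_{\sigma\in\mathrm{Gal}(H/K)}\chi(\sigma)^{-1}\sigma y .$$

Now let $F=\mathbb Q$ and $S=\{p\}$. By uniqueness, $\tau\mapsto\Phi_{\bar\tau}$ is the $\bar\psi$-primitive. So the class $y$ attached to $\psi-\bar\psi$ is
$$\int\psi\Big(\frac{\xi-\tau^\circ}{\xi-\bar\tau^\circ}\Big)\,d\mu(\xi)(Q).\tag{2.3}$$
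The measure $\mu(\cdot)(Q)$ is a nonzero multiple of the Kummer image of the Heegner point measure of [DF]. Extend scalars to $K_p$ and take for $\psi$ the branch of the logarithm killing $q_p$. Then (2.3) is the mock plectic invariant $\mathcal Q$, up to a nonzero rational factor.

## 3. Construction of the primitive

In §§3–5, $B$ is indefinite. We assume that every $\psi_{\mathfrak p}$ is nonzero, since otherwise $\Phi=0$ is a primitive.

### 3.1. The Hida family

Let $Y_n$, $X_n$, $J_n$ have level at $S$ given by the matrices that are upper unipotent modulo $p^n$. For $a\in\mathcal O_S\cap F_S^\times$ put
$$U_a=\sum_{b\in\mathcal O_S/a}\begin{pmatrix}a&b\\0&1\end{pmatrix},\qquad e=\lim U_p^{n!},\qquad \mathcal M_n=e\,T_pJ_n.$$
On ordinary parts, $a\mapsto U_a$ extends to an action of $F_S^\times$. We use two standard facts from Hida theory [Hi], [Wi].

**(H1)** The module $\varprojlim eH_1(Y_{n,\bar F},O)$ is finite projective over $\Lambda=O[[\mathcal O_S^\times]]$. Its coinvariants are the ordinary homology at level $\mathrm{Iw}$. (The reason is that $e$ kills $H_0$ and $H_2$.)

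**(H2)** For $\mathfrak p\in S$ there is a saturated $\Gamma_{F_{\mathfrak p}}$-stable submodule $\mathcal M_n^+\subset\mathcal M_n$, compatible with $n$. For $a\in F_{\mathfrak p}^\times$, the element $\mathrm{art}(a)$ acts as $\chi_{\rm cyc}(\mathrm{art}\,a)U_a$ on $\mathcal M_n^+$, and as $U_a^{-1}$ on the quotient $\mathcal M_n^-$.

Let $R=L[[\epsilon_{\mathfrak p}:\mathfrak p\in S]]$, with maximal ideal $\mathfrak m$, and put $\epsilon_S=\prod\epsilon_{\mathfrak p}$. Map $\Lambda$ to $R$ by
$$a\mapsto\exp\Big(\tfrac12\sum_S\epsilon_{\mathfrak p}\psi_{\mathfrak p}(a_{\mathfrak p})\Big).$$
Continuous maps and cohomology with coefficients in $R$-modules are understood as limits over the quotients by $\mathfrak m^j$.

Tensor the module in (H1) with $R$, and localize at the Hecke eigenvalues of $A$. By multiplicity one, we obtain a free $R$-module $\mathbb V$ of rank two with $\mathbb V/\mathfrak m=V$. Since $V$ is absolutely irreducible, the operators $U_a$ act on $\mathbb V$ through a character $\delta=\prod\delta_{\mathfrak p}:F_S^\times\to R^\times$. It satisfies $\delta\circ\det\equiv\mathrm{sgn}\pmod{\mathfrak m}$.

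The Galois action on the contribution of the cusps is abelian, so that contribution maps to zero in $\mathbb V$. We therefore get an element $\alpha_0\in\mathcal A(\mathbb V)$ which factors through $\varprojlim\mathcal M_n$ and satisfies
$$U_a\alpha_0=\delta(a)\alpha_0,\qquad \alpha_0\equiv\varphi\pmod{\mathfrak m}.$$

The two characters in (H2) are distinct modulo $\mathfrak m$. So for each $\mathfrak p\in S$ there is an exact sequence of $\Gamma_{F_{\mathfrak p}}$-modules
$$0\to\mathbb V^+\to\mathbb V\to\mathbb V^-\to0,\qquad \mathbb V^+\simeq R(\chi_{\rm cyc}\delta_{\mathfrak p}),\quad \mathbb V^-\simeq R(\delta_{\mathfrak p}^{-1}).\tag{3.1}$$
Modulo $\mathfrak m$, its extension class is a nonzero multiple of the Kummer class of $q_{\mathfrak p}$. This class lifts modulo $\mathfrak m^2$, so its cup product with $\delta_{\mathfrak p}^2-1\in\mathrm{Hom}(F_{\mathfrak p}^\times,\mathfrak m/\mathfrak m^2)$ vanishes. As in [GS], this gives
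$$\delta_{\mathfrak p}^2(q_{\mathfrak p})\equiv1\pmod{\mathfrak m^2}.\tag{3.2}$$

### 3.2. Division by $\epsilon_S$

Let $\mathcal I$ be the module of continuous functions $\phi:\prod_S(F_{\mathfrak p}^2\smallsetminus0)\to R$ with $\phi(bv)=\delta(b)^2\phi(v)$ for $b\in F_S^\times$. Let $G_S$ act by
$$(g\phi)(v)=\delta(\det g)\phi(g^{-1}v).$$
This is the induction of $\delta$ from the lower Borel subgroup. Let $\phi_0$ be the function supported above $\mathcal O_S\subset\mathbb P^1(F_S)$ with $\phi_0(\xi,1)=1$ for $\xi\in\mathcal O_S$. Then $U_a\phi_0=\delta(a)\phi_0$.

There is a continuous $R[G_S]$-linear map
$$\alpha:\mathcal I\to\mathcal A(\mathbb V),\qquad \alpha(\phi_0)=\alpha_0.$$
To construct it, choose for each $j$ an $O$-order in $R/\mathfrak m^j$ containing the values of $\delta$ and of the characters $\Psi_{\mathfrak p}$ defined below. Choose a lattice $M_j\subset\mathbb V/\mathfrak m^j$ which is stable under this order and under $\Gamma_F$, and which contains the image of $\alpha_0$. With these integral coefficients reduced modulo $p^m$, the existence and uniqueness of $\alpha$ is the adjunction between parabolic induction and ordinary parts [Em, Theorem 4.4.6]. Now pass to the limit. Modulo $\mathfrak m$, the map $\alpha$ is integration against $\mu$.

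The module $\mathbb V/\epsilon_{\mathfrak p}$ is filtered by copies of $V$. Lemma 2.1 therefore gives:

$(\ast)$ If $\phi \bmod\epsilon_{\mathfrak p}$ is fixed by a conjugate of $\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$, then $\epsilon_{\mathfrak p}$ divides $\alpha(\phi)$.

Let $\Psi_{\mathfrak p}:K_{\mathfrak p}^\times\to R^\times$ be the character equal to $\delta_{\mathfrak p}^2$ on $F_{\mathfrak p}^\times$ and to $\exp(\epsilon_{\mathfrak p}\psi_{\mathfrak p})$ on $\mathcal O_{K_{\mathfrak p}}^\times$.

**Lemma 3.1.** We have $\Psi_{\mathfrak p}\equiv1+\epsilon_{\mathfrak p}\psi_{\mathfrak p}\pmod{\epsilon_{\mathfrak p}\mathfrak m}$.

*Proof.* Put $u=\delta_{\mathfrak p}(\varpi)^2$ for a uniformizer $\varpi$. Work modulo $\epsilon_{\mathfrak p}$, where $\delta_{\mathfrak p}$ is unramified. In the $\mathfrak p$-variable consider the functions
$$\phi_1=u^{\min(\operatorname{ord}v_1,\operatorname{ord}v_2)},\qquad \phi_2=u^{\min(1+\operatorname{ord}v_1,\operatorname{ord}v_2)},$$
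and multiply them by the factors of $\phi_0$ in the other variables. Both satisfy the hypothesis of $(\ast)$, and $u\phi_1-\phi_2=(u-1)\phi_0$. So $\epsilon_{\mathfrak p}$ divides $(u-1)\alpha_0$. Since $\alpha_0\not\equiv0 \bmod\mathfrak m$, it divides $u-1$.

Hence $(\Psi_{\mathfrak p}-1)/\epsilon_{\mathfrak p}\bmod\mathfrak m$ is a homomorphism $K_{\mathfrak p}^\times\to L$. It agrees with $\psi_{\mathfrak p}$ on units, and it kills $q_{\mathfrak p}$ by (3.2). So it equals $\psi_{\mathfrak p}$. ∎

For $\tau\in\mathcal H_S$ put
$$\phi_\tau(v)=\prod_S\Psi_{\mathfrak p}(f_{\tau_{\mathfrak p}}(v_{\mathfrak p}))\in\mathcal I .$$
Modulo $\epsilon_{\mathfrak p}$, this function is fixed by the stabilizer of the lattice $f_{\tau_{\mathfrak p}}^{-1}(\mathcal O_{K_{\mathfrak p}})$. By $(\ast)$, and because $\mathbb V$ is free over the factorial ring $R$, we may define
$$\widetilde\Phi_\tau=\epsilon_S^{-1}\alpha(\phi_\tau)\in\mathcal A(\mathbb V),\qquad \Phi_\tau=\widetilde\Phi_\tau\bmod\mathfrak m .$$

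**Proposition 3.2.** The map $\Phi$ is a $\psi$-primitive.

*Proof.* The linear form $f_\tau\circ g^{-1}$ is a constant multiple of $f_{g\tau}$. So $g\phi_\tau$ is $\phi_{g\tau}$ times an element of $R$ congruent to $\mathrm{sgn}(g)$. This gives (P1).

By Lemma 3.1, the function $\prod_S(\Psi_{\mathfrak p}\circ f_{\tau_{\mathfrak p}}-\Psi_{\mathfrak p}\circ f_{\tau'_{\mathfrak p}})$ is $\epsilon_S$ times an element of $\mathcal I$ that reduces to $\prod_S\psi_{\mathfrak p}(f_{\tau_{\mathfrak p}}/f_{\tau'_{\mathfrak p}})$. Applying $\alpha$ gives (P2). ∎

By (2.1), $C_S$ acts on $\phi_{\tau^\circ}$ through the character $\omega(t)=\delta(t\bar t)\prod_S\Psi_{\mathfrak p}(t_{\mathfrak p})^{-1}$. Put $\mathbb W=\mathbb V\otimes\omega^{-1}$. Then (2.2) gives classes
$$\tilde{\mathbf y}=\widetilde\Phi_{\tau^\circ}(Q),\qquad \mathbf y=\epsilon_S\tilde{\mathbf y}=\alpha(\phi_{\tau^\circ})(Q)\qquad\text{in }H^1(H,\mathbb W),$$
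and $\tilde{\mathbf y}$ reduces to $y$. At a place of $H$ above $\mathfrak p$, the sequence (3.1) shows that for $t\in K_{\mathfrak p}^\times$,
$$\mathrm{art}(t)\text{ acts on }\mathbb W^+\text{ by }\chi_{\rm cyc}(\mathrm{art}\,t)\Psi_{\mathfrak p}(t),\quad\text{and on }\mathbb W^-\text{ by }\Psi_{\mathfrak p}(\bar t)^{-1}.\tag{3.3}$$

## 4. Local conditions

Let $W_{\mathfrak p}=H^1(K_{\mathfrak p},V)$, let $\langle\,,\rangle$ be the Tate pairing, and let $\sigma_{\mathfrak p}$ generate $\mathrm{Gal}(K_{\mathfrak p}/F_{\mathfrak p})$. The form $(u,v)_{\mathfrak p}=\langle u,\sigma_{\mathfrak p}v\rangle$ is symmetric and nondegenerate, and $N_{\mathfrak p}$ is Lagrangian for it.

The space $(\ker\psi_{\mathfrak p})^\perp/\ker\psi_{\mathfrak p}$ is a hyperbolic plane, so it has exactly two isotropic lines. Hence there is a unique Lagrangian $\mathcal L_{\mathfrak p}\subset W_{\mathfrak p}$ with
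$$\mathcal L_{\mathfrak p}\cap N_{\mathfrak p}=\ker\psi_{\mathfrak p}.$$

Let $\mathrm{Sel}^S\subset H^1(H,V)^\chi$ consist of the classes that lie in $H^1_f$ at all places not above $S$. Define
$$\mathrm{Sel}_\psi=\{x\in\mathrm{Sel}^S:\ \mathrm{loc}_{\mathfrak p}x\in\mathcal L_{\mathfrak p}\text{ for all }\mathfrak p\in S\}.$$
Complex conjugation exchanges the $\chi$- and $\chi^{-1}$-parts of $H^1(H,V)$. Poitou–Tate duality therefore gives constants $b_{\mathfrak p}\in L^\times$ such that
$$\text{the image of }\mathrm{Sel}^S\text{ in }\textstyle\bigoplus_S W_{\mathfrak p}\text{ is Lagrangian for }\sum b_{\mathfrak p}(\,,)_{\mathfrak p}.\tag{4.1}$$

**Proposition 4.1.** For every choice of $g_0$ and $Z$, and every finite place $w$ of $H$:

(a) if $w$ is not above $S$, then $\mathrm{loc}_w y\in H^1_f(H_w,V)$;

(b) if $w$ is above $\mathfrak p\in S$, then $\mathrm{loc}_wy\in\mathcal L_{\mathfrak p}$.

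In particular $\kappa^\chi(\psi)\in\mathrm{Sel}_\psi$.

*Proof of (a).* By (F3) we may assume $w\mid p$. Scale $\Phi_{\tau^\circ}$ so that it takes values in $M$. The level at the prime below $w$ is fixed, so only finitely many inertial types occur in the $J_U$, by local–global compatibility [Ca]. Hence $A$ and all the $J_U$ are semistable over a single finite extension $k/H_w$.

Let $\mathcal E$ be the extension of $O$ by $M$ defined by $y|_{\Gamma_k}$. The extension $H_\infty/H$ is unramified at $w$. So, over some finite unramified $k'/k$, the class $y\bmod p^m$ is the push-forward of a Kummer class on some $J_U$. Thus $\mathcal E/p^m$, restricted to $\Gamma_{k'}$, is a quotient of a lattice in a semistable representation with weights in $\{0,1\}$.

Now $\mathcal E/p^m$ embeds in the induction of its restriction, and unramified induction preserves semistability. By (F2), $\mathcal E[1/p]$ is semistable. Conclude by (F3).

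*Proof of (b).* Put $k=H_w=K_{\mathfrak p}$.

*Step 1: the class $\mathbf y$ maps to zero in $H^1(k,\mathbb W^-)$.* Fix $j$ and $m$, and give $\overline M=M_j/p^m$ the filtration induced by (3.1). By compactness, for some $n_0$ the map $\alpha_0:\mathbf J\to\overline M$ factors through a map $\mathcal M_{n_0}\to\overline M$ that respects the Galois action, $U_p$ and the filtrations.

Let $\pi=\mathrm{diag}(p,1)\in G_S$. Let $C_n\subset C_S$ be the stabilizer of the ball $p^n\mathcal O_S$, with fixed field $H_{(n)}\subset H_\infty$. The group $C_n$ is the image of $1+p^n\mathcal O_{K,S}$. For $n\ge n_0$, the image $Q_n$ of $Q\pi^n$ on $X_{n_0}$ is therefore defined over $H_{(n)}$.

The group $C_n/C_{n+1}$ permutes the cosets of $p^{n+1}\mathcal O_S$ in $p^n\mathcal O_S$ simply transitively. So the trace of $Q_{n+1}$ is $Q_nU_p$, and the classes
$$z_n=U_p^{-n}e\,\mathrm{Kum}(\eta Q_n)\in H^1(H_{(n)},\mathcal M_{n_0})$$
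are compatible under corestriction.

Let $k_n$ be the completion of $H_{(n)}$ at any place above $\mathfrak p$. Inertia acts on $\mathcal M_{n_0}^-$ through a finite group, so $H^1_e(k_n,\mathcal M^-_{n_0}[1/p])=0$. By (F3), the image of $z_n$ in $H^1(k_n,\mathcal M_{n_0}^-)$ is torsion.

This torsion subgroup is the quotient of $H^0(k_n,\mathcal M_{n_0}^-\otimes\mathbb Q_p/\mathbb Z_p)$ by its divisible part. Since $k_n/k$ is totally ramified, the image of $\Gamma_{k_n}$ in $\mathrm{Aut}(\mathcal M_{n_0}^-)$ has bounded index in the image of $\Gamma_k$. It is therefore independent of $n$ for large $n$. From then on the torsion subgroups are one fixed finite $p$-group, on which corestriction is multiplication by the degree. The degrees are divisible by arbitrarily large powers of $p$. Hence every $z_n$ maps to zero in $H^1(k_n,\mathcal M_{n_0}^-)$.

The group $C_S$ acts simply transitively on $\mathbb P^1(F_S)$. So for large $n$, modulo $\mathfrak m^j$ and $p^m$,
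$$\phi_{\tau^\circ}\equiv\phi_{\tau^\circ}(0,1)\sum_{t\in C_S/C_n}\omega(t)^{-1}\delta(p)^{-n}\,t\pi^n\phi_0 .$$
It follows that $\mathbf y$ and $\phi_{\tau^\circ}(0,1)\,\mathrm{cor}_{H_{(n)}/H}(\alpha_0z_n)$, as classes in $H^1(H,\overline M\otimes\omega^{-1})$, have the same restriction to $H_\infty$. By (F1), their difference is killed by a power of $p$ independent of $m$. That power then kills the image of $\mathbf y$ in $H^1(k,\overline M^-\otimes\omega^{-1})$. Letting $m$ and then $j$ grow proves Step 1.

*Step 2: identification of the Lagrangian.* Specialize all the $\epsilon_{\mathfrak p}$ to one variable $\epsilon$, keeping the notation. Since $H^0(k,V)=H^2(k,V)=0$, the module $H^1(k,\mathbb W)$ is free over $L[[\epsilon]]$ of rank $2[k:\mathbb Q_p]$, and it reduces to $W_{\mathfrak p}$.

Let $\mathbb L$ be the saturation of the image of $H^1(k,\mathbb W^+)$. Equivalently, $\mathbb L$ is the preimage of the torsion submodule of $H^1(k,\mathbb W^-)$. By Step 1, $\mathrm{loc}_w\tilde{\mathbf y}\in\mathbb L$. It suffices to show that the reduction $\overline{\mathbb L}$ equals $\mathcal L_{\mathfrak p}$.

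By (3.3) and the local Euler characteristic formula, $\mathbb L$ has rank $[k:\mathbb Q_p]$. The form $(\,,)_{\mathfrak p}$ extends to $H^1(k,\mathbb W)$, because $\det\mathbb V=\chi_{\rm cyc}$ locally and $\omega(\bar t)=\omega(t)^{-1}$. The line $\mathbb V^+$ is isotropic, so $\mathbb L$ is isotropic. Thus $\overline{\mathbb L}$ is Lagrangian.

Since $\psi_{\mathfrak p}\ne0$, Lemma 3.1 and (3.3) have two consequences. First, the torsion of $H^1(k,\mathbb W^-)$ is generated by the cocycle $(\Psi_{\mathfrak p}(\bar t)^{-1}-1)/\epsilon$, which reduces to $-\bar\psi_{\mathfrak p}$. Second, reduction is an isomorphism $H^2(k,\mathbb W^+)\simeq H^2(k,L(1))$.

The obstruction to lifting that cocycle to $H^1(k,\mathbb W)$ is therefore a multiple of $\bar\psi_{\mathfrak p}(q_{\mathfrak p})=0$. So the image of $\overline{\mathbb L}$ in $H^1(k,L)=\mathrm{Hom}(k^\times,L)$ is exactly $L\bar\psi_{\mathfrak p}$.

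If $v\in W_{\mathfrak p}$ has image $\bar\psi_{\mathfrak p}$ and $u\in N_{\mathfrak p}$, then $(u,v)_{\mathfrak p}=\pm\psi_{\mathfrak p}(u)$ by local class field theory. Hence
$$\overline{\mathbb L}\cap N_{\mathfrak p}=\overline{\mathbb L}^{\perp}\cap N_{\mathfrak p}=\ker\psi_{\mathfrak p},$$
and so $\overline{\mathbb L}=\mathcal L_{\mathfrak p}$. ∎

## 5. Theorem D in the indefinite case

Scale $\Phi_{\tau^\circ}$ so that it takes values in $M$. Put $M_\chi=M\otimes\chi^{-1}$, so that $H^1(K,M_\chi)\otimes L=H^1(H,V)^\chi$. Put $\kappa=\mathrm{cor}_{H/K}\,y$, a nonzero multiple of $\kappa^\chi(\psi)$.

### 5.1. Derivative classes

Consider primes $\ell\nmid p\ell_0$ that are good for $A$, inert in $K$, and satisfy $g_{0,\ell}\in U_\ell$ and $C(F_\ell)\subset Z$. These are almost all the inert primes. Let $\lambda$ be the prime of $K$ above $\ell$.

For a squarefree product $n$ of such primes, replace $g_0$ by $g_0\prod_{\ell\mid n}\mathrm{diag}(\varpi_\ell,1)$ and shrink $Z$ accordingly. This gives a CM point $Q[n]$, a field $H_n$, and a class $y_n\in H^1(H_n,M)$. We have $\mathrm{Gal}(H_n/H)=\prod_{\ell\mid n}\Delta_\ell$, where $\Delta_\ell=\langle\sigma_\ell\rangle$ is the inertia group at $\lambda$ and has order $|\ell|+1$. If $\ell\nmid n$, then $\lambda$ splits completely in $H_nH_\infty$.

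For $\ell\nmid n$, the $\Delta_\ell$-orbit of $Q[n\ell]$ is the divisor $Q[n]T_\ell$. All its points have the same reduction at a prime above $\ell$. By the Eichler–Shimura congruence, this reduction is the Frobenius image of that of $Q[n]$. These statements hold on every $X_U$. Hence, for any arithmetic Frobenius $g\in\Gamma_F$ at $\ell$,
$$\mathrm{cor}\,y_{n\ell}=a_\ell y_n,\qquad y_{n\ell}(\mathrm{Frob}_\lambda)=\rho(g)\,y_n(\mathrm{Frob}_\lambda)\ \text{ in }M/(\rho(g)^2-1)M.\tag{5.1}$$
Here both classes are unramified at the place determined by $g$, and are evaluated there.

Let $\mathcal P_m$ be the set of these primes for which $p^m$ divides both $|\ell|+1$ and $a_\ell$. For $\ell\in\mathcal P_m$, the group $\Gamma_{K_\lambda}$ acts trivially on $M_\chi/p^m$.

Let $n$ be a squarefree product of primes in $\mathcal P_m$, and put $D_n=\prod_{\ell\mid n}\sum_{i=1}^{|\ell|}i\sigma_\ell^i$. The identity $(\sigma_\ell-1)D_\ell=|\ell|+1-\sum_i\sigma_\ell^i$ and (5.1) show that $D_ny_n\bmod p^m$ is invariant under $\mathrm{Gal}(H_n/H)$.

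Fix $a$ such that $p^a$ kills $H^0(K^{ab},V/M)$. By inflation–restriction, $p^aD_ny_n$ has a preimage in $H^1(H,M/p^m)$, unique up to $p^a$-torsion. Let $d_n$ be $p^a$ times such a preimage, and put
$$\kappa_n=\mathrm{cor}_{H/K}\,d_n\in H^1(K,M_\chi/p^m).$$
In particular $\kappa_1=p^{2a}\kappa$.

**Lemma 5.1.** Let $\ell\in\mathcal P_m$ with $\ell\nmid n$. Let $g$ be a Frobenius at a place of $\bar F$ above $\ell$, and let $\gamma$ be an element of the inertia group there that lifts $\sigma_\ell$. Then
$$\kappa_{n\ell}(\gamma)=\pm\rho(g)\,\kappa_n(g^2).$$

*Proof.* Let $y'$ be a cocycle representing $D_ny_n$. By Shapiro's lemma, $D_ny_{n\ell}$ is represented by a cocycle $Y:\Gamma_{H_n}\to M[\Delta_\ell]$. By (5.1), we may take its augmentation to be $a_\ell y'$.

Map $O[\Delta_\ell]$ to $(O/p^m)[\theta]/(\theta^2)$ by $\sigma_\ell\mapsto1+\theta$. Then $Y$ maps to $\theta Y_1$, where $Y_1$ is a cocycle with values in $M/p^m$. The restriction of $Y_1$ to $H_{n\ell}$ represents $\pm D_{n\ell}y_{n\ell}$. Hence $d_{n\ell}|_{H_n}=\pm p^{2a}[Y_1]$.

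By the second relation in (5.1), on $\Gamma_{K_\lambda}$ we can write
$$Y=\Big(\sum_i\sigma_\ell^i\Big)u+\partial b,$$
where $u$ is the unramified cocycle with $u(g^2)=\rho(g)y'(g^2)$, and $b\in M[\Delta_\ell]$. Let $b_0$ be the augmentation of $b$. Evaluating at $\gamma$ gives $Y_1(\gamma)=\pm b_0$. Evaluating the augmentation at $g^2$ gives
$$\big(a_\ell-(|\ell|+1)\rho(g)\big)y'(g^2)=(\rho(g)^2-1)b_0 .$$

By Cayley–Hamilton, the operator on the left is $-|\ell|\rho(g)^{-1}(\rho(g)^2-1)$. Since $\rho(g)^2-1$ is injective on $M$, we get $b_0\equiv\rho(g)y'(g^2)\pmod{p^m}$.

Thus $d_{n\ell}(\gamma)=\pm\rho(g)d_n(g^2)$, with a sign independent of the place. Apply this to the conjugates of $(g,\gamma)$ under $\Gamma_K/\Gamma_H$ and sum. ∎

### 5.2. Reciprocity

Let $c\in\Gamma_F$ be a complex conjugation, and put $\Omega=\Gamma_{H(A[p^\infty])}$. Every class $u$ under consideration restricts to a homomorphism on $\Omega$. Put
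$$u[h]=u(h)+u(chc)\qquad(h\in\Omega).$$
We write $\wedge$ for the Weil pairing.

Fix $m$ and finitely many classes modulo $p^m$. Choose a finite Galois extension of $F$ which contains $H(A[p^m])$ and over which these classes vanish. Say that $\ell$ *approximates* $h$ if some Frobenius $g$ at $\ell$ agrees with $hc$ on this extension. By Chebotarev's theorem there are infinitely many such $\ell$. Almost all of them lie in $\mathcal P_m$, and they satisfy $u(g^2)=u[h]$ for each of the given classes $u$.

Fix $x\in H^1(K,M_\chi)$ with image in $\mathrm{Sel}_\psi$.

**Lemma 5.2.** There is an integer $\nu\neq0$, independent of $m$ and $n$, with the following property. If $x\bmod p^m$ is locally trivial at the primes dividing $n$, then
$$\nu\cdot x[h]\wedge\kappa_n[h]\equiv0\pmod{p^m}\qquad\text{for all }h\in\Omega.$$

*Proof.* Choose $\ell\nmid n$ approximating $h$ for the classes $x$ and $\kappa_n$. Let $x^c\in H^1(K,M_{\chi^{-1}})$ be the conjugate class, given by $x^c(\sigma)=\rho(c)x(c\sigma c)$. Global reciprocity gives $\sum_v\langle\kappa_{n\ell},x^c\rangle_v=0$. The term at $v$ equals $\sum_{w\mid v}\langle d_{n\ell},x^c\rangle_w$. There are four kinds of places.

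* A prime $\mathfrak p\in S$ splits completely in $H_{n\ell}/K$. By Proposition 4.1(b), $\mathrm{loc}_wd_{n\ell}$ is the reduction of an integral class in $\mathcal L_{\mathfrak p}$. Since $\mathrm{loc}_wx^c\in\sigma_{\mathfrak p}\mathcal L_{\mathfrak p}$, the term is zero.
* At $v\mid n$ the term is zero by hypothesis.
* At $v\nmid n\ell$ outside $S$, the class $x^c$ is a Kummer class. By Proposition 4.1(a), $d_{n\ell}$ becomes one over an unramified extension. So the term is killed by the order of the geometric component group of $A$ over $H_w$ [Mi, I.3.8]. Let $\nu$ be the product of these orders.
* At $\lambda$, the class $x^c$ is unramified and $x^c(g^2)=\rho(c)x[h]$. The term is a unit times $\kappa_{n\ell}(\gamma)\wedge x^c(g^2)$. By Lemma 5.1 this is $\pm\kappa_n[h]\wedge x[h]$.

The lemma follows. ∎

### 5.3. The descent

Assume $\kappa\ne0$ in $H^1(H,V)$. We show that $x\in L\kappa$.

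By (F1), $V$ is absolutely irreducible for $\Gamma_H$, and $\rho(\Gamma_H)$ contains a nontrivial scalar. So $H^1(H,V)$ embeds in $\mathrm{Hom}_{\Gamma_H}(\Omega,V)$. Moreover, linearly independent classes $u_1,\dots,u_j$ define a homomorphism $\Omega\to V^j$ whose image spans $V^j$. Being a subgroup, this image is Zariski dense.

Write $u=u^++u^-$ for the decomposition of $u\in H^1(H,V)$ under $c$. Write $v_\pm$ for the coordinates of $v\in V$ in an eigenbasis of $\rho(c)$. Then $u[h]$ has coordinates $2u^+(h)_+$ and $2u^-(h)_-$. Lemma 5.2, with $n=1$ and $m\to\infty$, gives
$$x^+(h)_+\,\kappa^-(h)_-=\kappa^+(h)_+\,x^-(h)_-\qquad(h\in\Omega).$$
By Zariski density, $x^+\otimes\kappa^-=\kappa^+\otimes x^-$. If $\kappa^+$ and $\kappa^-$ are both nonzero, this gives $x\in L\kappa$.

Otherwise, say $\kappa=\kappa^+$; the other case is symmetric. Then $x=x^+$. Also $\kappa$ lies in both the $\chi$- and the $\chi^{-1}$-part, so $\chi^2=1$ and $L=\mathbb Q_p$.

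Suppose that $x$ and $\kappa$ are linearly independent. The image of $h\mapsto(x(h)_+,\kappa(h)_+)$ is then a lattice in $\mathbb Q_p^2$. So we may fix $h_0,h_1\in\Omega$ with
$$x[h_0]=0,\qquad\kappa[h_0]\neq0,\qquad x[h_1]\neq0.$$
The last two vectors lie on the $+1$-eigenline of $\rho(c)$. By (F1), we may fix $\sigma\in\Gamma_H$ such that $\rho(\sigma)$ does not preserve this line. Then the number
$$\vartheta=x[h_1]\wedge\big(\rho(\sigma)-\rho(c\sigma c)\big)\kappa[h_0]$$
is nonzero, and it does not depend on $m$.

For each $m$, choose $\ell$ approximating $h_0$ for the classes $x$ and $\kappa$. Take $g$ and $\gamma$ as in Lemma 5.1. Since $x(g^2)\equiv x[h_0]=0$, the class $x\bmod p^m$ is locally trivial at $\lambda$. Lemma 5.1 gives
$$\kappa_\ell(\gamma)=\pm p^{2a}\kappa[h_0].$$
The elements $c$ and $g$ agree on $H(A[p^m])$. So the tame relation gives
$$\kappa_\ell(c\gamma c)=\kappa_\ell(g\gamma g^{-1})=|\ell|\,\kappa_\ell(\gamma)=-\kappa_\ell(\gamma).$$

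Put $h=\sigma\gamma\sigma^{-1}\in\Omega$. Since $x$ is unramified at $\lambda$, we obtain
$$x[h]=0,\qquad \kappa_\ell[h]=\big(\rho(\sigma)-\rho(c\sigma c)\big)\kappa_\ell(\gamma).$$
Apply Lemma 5.2 with $n=\ell$ to $h_1h$ and to $h_1$, and subtract. The result is $\nu p^{2a}\vartheta\equiv0\pmod{p^m}$, which is false for large $m$.

Hence $x\in L\kappa$. This proves Theorem D in the indefinite case. ∎

## 6. The definite case

Let $B$ be definite. Choose $\mathfrak q\in S$, and put $S'=S\smallsetminus\{\mathfrak q\}$, $\psi'=(\psi_{\mathfrak p})_{\mathfrak p\in S'}$ and $k=K_{\mathfrak q}$. Let $B'\supset K$ be obtained from $B$ by switching the invariants at $\mathfrak q$ and at one real place. Identify $B$ and $B'$ over $\mathbb A_f^{\mathfrak q}$, compatibly with $K$. Let $X$, $\varphi'$, $\Phi'$ and $\kappa^\chi(\psi')$ be the objects attached to $(B',S',\psi')$.

We recall the Čerednik–Drinfeld theorem and the resulting description of the modular parametrization; see [BD1], [Mo] and [Ne2, §1]. Over $k$, the curve $X_U$ is the quotient by $G(F)$ of
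$$(\text{Drinfeld's half plane})\times G(\mathbb A_f^{\mathfrak q})/U^{\mathfrak q}\times\mathbb Z/2,$$
compatibly with the Hecke action. The group $G(F)$ acts on $\mathbb Z/2$ through the $\mathfrak q$-adic valuation of the reduced norm. Translation on $\mathbb Z/2$ is the Atkin–Lehner involution $w_{\mathfrak q}$, which acts on $\varphi'$ by $a_{\mathfrak q}$.

For $\tau\in\mathcal H_{\mathfrak q}$ and $g\in G(F)\backslash G(\mathbb A_f)$ we thus have a point
$$\{\tau,g\}=[\,g_{\mathfrak q}\tau,\ g^{\mathfrak q},\ \operatorname{ord}\det g_{\mathfrak q}\,]\in X(k).$$
On degree zero divisors, the modular parametrization is given by multiplicative integration against the harmonic cocycle of $A$. Explicitly, there is a constant $\nu_0\in L^\times$ such that
$$\psi_{\mathfrak q}\big(\varphi'(\{\tau,g\})-\varphi'(\{\tau_1,g\})\big)=\nu_0\int_{\mathbb P^1(F_{\mathfrak q})\times\mathcal O_{S'}}\psi_{\mathfrak q}\Big(\frac{\xi_{\mathfrak q}-\tau}{\xi_{\mathfrak q}-\tau_1}\Big)d\mu(\xi)(g).\tag{6.1}$$

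**Proposition 6.1.** A $\psi$-primitive exists for $B$. Moreover, $P^\chi(\psi)$ is a nonzero constant times $\psi_{\mathfrak q}(\mathrm{loc}_{\mathfrak q}\,\kappa^\chi(\psi'))$.

*Proof.* Extend $\psi_{\mathfrak q}$ to a linear form on $W_{\mathfrak q}$. For $\tau\in\mathcal H_{\mathfrak q}$ and $\tau'\in\mathcal H_{S'}$ put
$$\Phi_{(\tau,\tau')}(g)=\nu_0^{-1}\,\psi_{\mathfrak q}\big(\Phi'_{\tau'}(\{\tau,g\})\big).$$
Kummer maps are locally constant modulo $p^m$, so this function of $g$ is continuous. It has the Hecke eigenvalues of $A$.

By Lemma 2.2, $w_{\mathfrak q}$ acts on $\Phi'$ by $a_{\mathfrak q}$. Together with (P1) for $\Phi'$, this gives (P1) for $\Phi$. For (P2), apply (P2) for $\Phi'$, approximate the integral over $\mathbb P^1(F_{S'})$ by Riemann sums, and apply (6.1) to each term. So $\Phi$ is the $\psi$-primitive.

It remains to match the CM points. Consider the tower of all levels away from $\mathfrak q$. Its point $\{\tau_{\mathfrak q}^\circ,1\}$ is fixed by the right action of $C(F)\subset G(\mathbb A_f^{\mathfrak q})$, and $t$ acts on the tangent line there by $\bar t/t$.

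In the complex uniformization, the Skolem–Noether theorem shows that the fixed points of $C(F)$ are the points $[z,t_0]w_{\mathfrak q}^i$ and $[\bar z,t_0]w_{\mathfrak q}^i$, with $t_0\in C(\mathbb A_f^{\mathfrak q})$. The tangent character is $\bar t/t$ for the first family and $t/\bar t$ for the second. Hence there are $t_0$ and $i$ such that
$$\{\tau_{\mathfrak q}^\circ,tg_0\}=[z,t_0tg_0]\,w_{\mathfrak q}^i\qquad\text{for all }t\in C(\mathbb A_f).$$
Summing against $\chi^{-1}$ and using Shimura's reciprocity law gives the formula. ∎

*Proof of Theorem D in the definite case.* Suppose $P^\chi(\psi)\neq0$, and put $\kappa=\kappa^\chi(\psi')$. By Proposition 6.1, $\psi_{\mathfrak q}(\mathrm{loc}_{\mathfrak q}\kappa)\neq0$. By §5, $\mathrm{Sel}_{\psi'}=L\kappa$.

Let $x\in\mathrm{Sel}_\psi$. In the relation (4.1) for the pair $(\kappa,x)$, the terms at $S'$ vanish. So $(\kappa,x)_{\mathfrak q}=0$. Thus $\mathrm{loc}_{\mathfrak q}x$ is orthogonal to $\ker\psi_{\mathfrak q}+L\,\mathrm{loc}_{\mathfrak q}\kappa=N_{\mathfrak q}$. It therefore lies in $N_{\mathfrak q}\cap\mathcal L_{\mathfrak q}=\ker\psi_{\mathfrak q}$.

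So $x\in\mathrm{Sel}_{\psi'}=L\kappa$ and $\psi_{\mathfrak q}(\mathrm{loc}_{\mathfrak q}x)=0$. Hence $x=0$. ∎

## 7. The regulator

Let $N=\bigoplus_SN_{\mathfrak p}$. Choose a Lagrangian complement to $N_{\mathfrak p}$ in each $W_{\mathfrak p}$, and identify it with $N_{\mathfrak p}^*$ using the form in (4.1). Then
$$\textstyle\bigoplus_S W_{\mathfrak p}=N\oplus N^*,\qquad \mathcal L_{\mathfrak p}=\ker\psi_{\mathfrak p}\oplus L\psi_{\mathfrak p}.$$

Let $N^*_0\subset N^*$ be the annihilator of the image of $\mathrm{Sel}$. By (4.1), projection to $N^*$ gives an exact sequence
$$0\to\mathrm{Sel}\to\mathrm{Sel}^S\to N_0^*\to0.$$
Choose a section and extend it to a linear map $u:N^*\to\mathrm{Sel}^S$.

For $\zeta'\in N^*$ and $\zeta\in N_0^*$, let $\beta(\zeta',\zeta)$ be the value of $\zeta'$ on the $N$-component of $u(\zeta)$. By (4.1), this pairing is alternating on $N_0^*$. Extend it to an alternating form $\beta$ on $N^*$.

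Let $x_1,\dots,x_s$ be a basis of $\mathrm{Sel}$. Consider the alternating matrix
$$\Xi_\psi=\begin{pmatrix}\big(\beta(\psi_{\mathfrak p},\psi_{\mathfrak q})\big)_{\mathfrak p,\mathfrak q}&\big(\psi_{\mathfrak p}(x_j)\big)_{\mathfrak p,j}\\[2pt]-\big(\psi_{\mathfrak q}(x_j)\big)_{j,\mathfrak q}&0\end{pmatrix}$$
of size $|S|+s$, and the linear map
$$\iota_\psi:L^S\oplus L^s\to\mathrm{Sel}^S,\qquad (\mathbf a,\mathbf b)\mapsto\sum_{\mathfrak q}\mathbf a_{\mathfrak q}\,u(\psi_{\mathfrak q})+\sum_j\mathbf b_jx_j .$$

**Lemma 7.1.** If every $\psi_{\mathfrak p}$ is nonzero, then $\iota_\psi$ induces an isomorphism $\ker\Xi_\psi\simeq\mathrm{Sel}_\psi$.

*Proof.* A class in $\mathrm{Sel}^S$ is uniquely of the form $u(\zeta)+\sum\mathbf b_jx_j$ with $\zeta\in N_0^*$. It lies in $\mathrm{Sel}_\psi$ if and only if $\zeta=\sum\mathbf a_{\mathfrak q}\psi_{\mathfrak q}$ for some $\mathbf a$ and every $\psi_{\mathfrak p}$ kills its $N$-component. The bottom rows of $\Xi_\psi$ express the condition $\zeta\in N_0^*$. The top rows express the condition on the $N$-component. ∎

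**Definition.** In the definite case, put $\mathrm{Reg}(\psi)=\mathrm{Pf}(\Xi_\psi)$. In the indefinite case, put
$$\mathrm{Reg}(\psi)=\iota_\psi\Big(\big((-1)^i\,\mathrm{Pf}(\Xi_\psi^{(i)})\big)_i\Big),$$
where $\Xi^{(i)}_\psi$ is obtained by deleting row and column $i$. The Pfaffian of a matrix of odd size is zero.

In both cases $\mathrm{Reg}$ is multilinear in $\psi$. For an alternating matrix of odd size, the vector of signed Pfaffians lies in the kernel, and it is nonzero exactly when the kernel is a line. So Lemma 7.1 gives the following, whenever every $\psi_{\mathfrak p}$ is nonzero.

* In the definite case, $\mathrm{Reg}(\psi)\neq0$ if and only if $\mathrm{Sel}_\psi=0$.
* In the indefinite case, $\mathrm{Reg}(\psi)\ne0$ if and only if $\dim\mathrm{Sel}_\psi=1$. It then spans $\mathrm{Sel}_\psi$.

**Lemma 7.2.** Let $f$ and $f'$ be multilinear forms on a product of finite-dimensional $L$-vector spaces. Suppose that $f$ vanishes wherever $f'$ does. Then $f\in Lf'$.

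*Proof.* If $f'=0$, then $f=0$. Otherwise, fix all the arguments but one. We get two linear forms with $\ker f'\subset\ker f$, so the first is a multiple of the second. Hence the rational function $f/f'$ is independent of each argument, and so it is constant. ∎

By this lemma, $\mathrm{Reg}$ is independent of all choices up to a nonzero scalar.

*Proof of Theorem A.* In the definite case, Theorem D shows that $P^\chi(\psi)\neq0$ implies $\mathrm{Reg}(\psi)\neq0$. Lemma 7.2 gives $P^\chi\in L\cdot\mathrm{Reg}$.

In the indefinite case, suppose $\kappa^\chi(\psi)\neq0$. By Theorem D, $\kappa^\chi(\psi)$ and $\mathrm{Reg}(\psi)$ span the same line. Apply Lemma 7.2 to the forms $\zeta(\kappa^\chi(\psi))$ and $\zeta(\mathrm{Reg}(\psi))$, with the extra argument $\zeta\in(\mathrm{Sel}^S)^*$. This gives $\kappa^\chi\in L\cdot\mathrm{Reg}$, and proves part 3.

If $s\not\equiv r\pmod2$, all the Pfaffians involved have odd size, so $\mathrm{Reg}=0$. If $s>r$, the zero block of $\Xi_\psi$ gives $\dim\ker\Xi_\psi\ge s-|S|>r-|S|$, and again $\mathrm{Reg}=0$. This proves part 1.

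If $s=r$, the zero block forces all the terms involving $\beta$ or $u$ to vanish. What remains is $\mathrm{Reg}=\pm\det(x_1\wedge\dots\wedge x_r)$. This proves part 2. ∎

For example, let $B$ be definite, $r=2$ and $s=0$. Each element of $W_{\mathfrak p_1}/N_{\mathfrak p_1}$ is the singular part of a unique global class that is finite at all other places. Localizing that class at $\mathfrak p_2$ gives a map $N_{\mathfrak p_1}^*\to N_{\mathfrak p_2}$. Theorem A says that $P^\chi$ is a multiple of this map.

*Proof of Corollary B.* There is an exact sequence
$$0\to(A(H)\otimes L)^\chi\to\mathrm{Sel}\to(T_p\text{Ш}(A/H)\otimes L)^\chi\to0,$$
so the hypothesis gives $s\ge r$. If $\Pi=0$, take $w=0$. If $\Pi\neq0$, then $s=r$ by part 1 of Theorem A. The first map is then an isomorphism and the last term vanishes. Now apply part 2. ∎

*Proof of Corollary C.* By (2.3), $\mathcal Q$ is a multiple of $\kappa^{1}(\psi-\bar\psi)$, where $\psi$ is the branch of the logarithm killing $q_p$. Tate's uniformization carries conjugation on $K_p^\times$ to $a_p\sigma_p$. So $\psi-\bar\psi$ is a multiple of $\log_E^{a_p}$.

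If $s=2$, apply part 2 of Theorem A. If $s$ is odd or $s>2$, then $\mathcal Q=0$ by part 1. If $s=0$, then $\mathcal Q=0$, because $L(E/K,1)=0$ implies that $\mathcal Q$ is a Selmer class ([DF, §3.7], [FG3]). The last assertion follows from the exact sequence in the proof of Corollary B. ∎
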